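\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The 3-D KP-II equation in critical spaces]{The sharp range of small data global well-posedness for the 3-D KP-II equation in critical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the KP-II equation in three space dimensions is globally well-posed for small data in the critical space $\dot H^{1/2,0}$. More generally this holds in the spaces $l^ql^pL^2$ of Koch and Li for $2\le p<3$, and for $p=3$, $q=1$. For all other exponents with $p\ge3$ the flow map is discontinuous. For $p=2$ the flow map is analytic if $q=1$, and it is not twice differentiable if $q>1$.
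\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns real solutions of the Kadomtsev--Petviashvili II equation
\begin{equation}\label{kp}
\partial_x\big(\partial_tu+\partial_x^3u+\partial_x(u^2)\big)+\Delta_yu=0,\qquad u(0)=u_0,
\end{equation}
where $t\in\R$ and $z=(x,y)\in\R\times\R^2$. Let $\zeta=(\xi,\eta)$ be dual to $z$, call $v=\eta/\xi$ the \emph{slope}, and put
\[
\omega(\zeta)=\xi^3-|\eta|^2/\xi,\qquad \cL=\partial_t-i\omega(D),\qquad S(t)=e^{it\omega(D)}.
\]
The equation then reads $\cL u+\partial_x(u^2)=0$. We shall use the following symmetries:
\begin{enumerate}
\item translations, and the reflection $(t,z)\mapsto(-t,-z)$;
\item the scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$;
\item the boosts $u\mapsto u(t,x+c\cdot y-|c|^2t,y-2ct)$, which add $c\in\R^2$ to all slopes.
\end{enumerate}

Koch and Li \cite{KL} introduced a scale of spaces adapted to these symmetries. For $\lambda\in2^\Z$ and $k\in\lambda\Z^2$ let $\Gamma_{\lambda,k}=\{\lambda\le|\xi|<2\lambda,\ |v-k|_\infty\le\lambda/2\}$, and set
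\[
d_\lambda(f)=\lambda^{\frac12}\Big\|\,\|\hat f\|_{L^2(\Gamma_{\lambda,k})}\Big\|_{l^p_k},\qquad \|f\|_{l^ql^pL^2}=\|d_\lambda(f)\|_{l^q_\lambda}.
\]
We regard $f$ as given by $\hat f\in L^2_{loc}(\{\xi\ne0\})$. The space $l^2l^2L^2$ is the critical Sobolev space $\dot H^{1/2,0}$, with norm $\||\xi|^{1/2}\hat f\|_{L^2}$.

The main theorem of \cite{KL} gives global solutions and an analytic flow map for small data when $1<p<2$ and $1\le q<\infty$. It is also shown there that the flow map is not twice differentiable when $p>2$, and the case $p=2$ is left open. We find that well-posedness persists up to $p=3$.

\begin{theorem}\label{main}
Let $2\le p<3$ and $1\le q<\infty$, or let $p=3$ and $q=1$. There is $\varepsilon>0$ with the following property. Suppose that $u_0\in l^ql^pL^2$ is real and
\begin{equation}\label{small}
\sup_\lambda d_\lambda(u_0)\le\varepsilon\quad\text{if }p<3,\qquad \sum_\lambda d_\lambda(u_0)\le\varepsilon\quad\text{if }p=3.
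\end{equation}
Then \eqref{kp} has a solution $u\in C(\R;l^ql^pL^2)$ with
\[
\sup_t\|u(t)\|_{l^ql^pL^2}\lesssim\|u_0\|_{l^ql^pL^2}.
\]
It is the only real solution with this datum in a fixed small ball of the space $X$ of Section \ref{spaces}. For every $T$ the map $u_0\mapsto u$ is continuous from the set \eqref{small} into $C([-T,T];l^ql^pL^2)$.
\end{theorem}

In particular \eqref{kp} is globally well-posed for small data in $\dot H^{1/2,0}$. The range of exponents cannot be enlarged to any other $p\ge3$.

\begin{theorem}\label{ill}
Let $3<p\le\infty$ and $1\le q<\infty$, or let $p=3$ and $1<q<\infty$. Let $u_0\neq0$ be real with $\hat u_0\in C_c^\infty(\{\xi\ne0\})$. There are data $u_0^n$ of the same kind and $T>0$ such that $u_0^n\to u_0$ in $l^ql^pL^2$, the classical solutions $u^n,u$ exist on $[-T,T]$, and $u^n(t)\not\to u(t)$ in $l^ql^pL^2$ whenever $0<|t|\le T$.
\end{theorem}

Together with \cite{KL}, this shows that for $1<p\le\infty$ and $1\le q<\infty$ small data well-posedness holds if and only if $p<3$ or $(p,q)=(3,1)$. Our last result answers the question about smoothness raised in \cite[Remark 1]{KL}.

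\begin{theorem}\label{smooth}
Let $p=2$.
\begin{enumerate}
\item If $q=1$, the flow map is analytic from a neighborhood of $0$ into $C_b(\R;l^1l^2L^2)$, and $S(-t)u(t)$ converges in $l^1l^2L^2$ as $t\to\pm\infty$.
\item If $1<q<\infty$ and $t\ne0$, the map $u_0\mapsto u(t)$ on $l^ql^2L^2$ is not twice differentiable at $0$.
\end{enumerate}
\end{theorem}

\begin{remark}
For general data the quadratic term is defined by a convergent series of products of frequency localized pieces, see Section \ref{quadratic}. If $u_0$ also belongs to $L^2$, then $u\in L^\infty_tL^2_z$ is a distributional solution in the usual sense. We make no claim about scattering when $(p,q)\ne(2,1)$.
\end{remark}

In two dimensions, Bourgain \cite{B} proved global well-posedness in $L^2$, and Hadac, Herr and Koch \cite{HHK} treated the critical space $\dot H^{-1/2,0}$ by iteration. In three dimensions local solutions were constructed by Tzvetkov \cite{Tz}, by Isaza, L\'opez and Mej\'ia \cite{ILM}, and by Hadac \cite{H}, who needs more than half a derivative in $x$ and some regularity in $y$. To our knowledge the range in \cite{KL} has remained the best one at the critical scaling.

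By Theorem \ref{smooth}, iteration cannot work in $\dot H^{1/2,0}$. Each dyadic low frequency rotates the phase of a high frequency wave, and the rotations are not summable. We therefore measure solutions by quantities which ignore the phase. The main one asks that $|\phi|^2$ lie below a density which is transported with nearly constant velocity, up to integrable sources. Two such densities with different velocities obey a bilinear $L^2$ estimate. The threshold $p=3$ comes from waves with $\xi\sim\mu$ and $|\eta|\sim\mu^{1/2}$, $\mu\to0$. At unit amplitude they have norm $\mu^{1-3/p}$, and they act as a time dependent shift in $x$.

Several ideas are borrowed. Interaction Morawetz estimates go back to \cite{CKSTT}, and their bilinear form to \cite{PV}. Their use together with corrected density-flux identities, uniformly over translations, is due to Ifrim and Tataru \cite{IT}; see \cite{IPT} for indefinite dispersion. We also use Whitney decompositions as in \cite{TVV}, frequency envelopes \cite{Tao}, and the iteration of Rubio de Francia \cite{R}. The decomposition by slopes and the need for an extra high modulation norm come from \cite{KL}. The counterexamples follow the approach of \cite{KT} and \cite{MST} to KP-I. An accumulation of phase over many scales also appears in Chen's recent work \cite{C} on two-dimensional KP-II.

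Section \ref{linear} contains the linear and bilinear estimates. Theorem \ref{main} is proved in Section \ref{proof}, and the other two theorems in Section \ref{last}.

The letters $\lambda,\mu,K,L,M,N$ denote dyadic numbers. Unless indicated, $L^2$ norms and the product $\la\cdot,\cdot\ra$ are taken over space-time. The \emph{spectrum} is the support of the Fourier transform, and the \emph{modulation} is $|\tau-\omega(\zeta)|$. The multiplier $Q_{\le N}$ is a smooth even cutoff, decreasing in the modulation, equal to $1$ for modulation $\le N$ and to $0$ for modulation $\ge2N$. We put $Q_{>N}=1-Q_{\le N}$ and $Q_N=Q_{\le2N}-Q_{\le N}$. Finally $\chi_T(t)=\chi(t/T)$, where $\chi$ is a real Schwartz function with $\chi(0)=1$ and spectrum in $[-1,1]$.

\section{Linear estimates and bilinear refinements}\label{linear}

\subsection{Blocks and a transport norm}

Fix a large integer $n_0$. A \emph{block} $A$ of frequency $\lambda$ is a point $(\xi_A,v_A)\in\frac\lambda{n_0}\Z^3$ with $\lambda\le|\xi_A|<2\lambda$. Choose a partition of unity $\sum_AP_A=1$ on $\{\xi\ne0\}$, where $P_A$ is a bump function of $(\xi,v)$ at scale $\lambda/n_0$ around $A$. We take it compatible with dyadic scaling, with $\zeta\mapsto-\zeta$, and, for each $\lambda$, with lattice translations of $v$. Two blocks are \emph{close} if their frequencies are comparable and $|v_A-v_C|\lesssim\lambda$.

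A \emph{family} of frequency $\lambda$ is a collection $u=(u_A)$, indexed by blocks of frequency $\lambda$, such that $u_A$ has spatial spectrum in the support of $P_A$. We also write $u$ for its sum. A function $u$ gives the families $u_\lambda=(P_Au)$. For $D\subset\R^2$, $u_D$ is the subfamily with $v_A\in D$.

The \emph{frame} of $A$ is obtained by boosting $v_A$ to $0$ and scaling $\lambda$ to $1$, with the amplitude normalized to preserve the $L^2_z$ norm. In this frame $P_A$ is supported in $|\zeta-\zeta_*|\le r_0$. Here $\zeta_*=(\xi_*,0,0)$, $1\le|\xi_*|<2$, and $r_0\sim1/n_0$. The group velocity at $\zeta_*$ is $V_*=(-3\xi_*^2,0,0)$. A function is \emph{admissible} for $A$ if in this frame its spatial spectrum lies in $|\zeta-\zeta_*|\le1/10$.

An \emph{average} is a space-time convolution with a measure of mass $\lesssim1$. On admissible functions $P_A$, $\lambda^{-1}\partial_x$, and $Q_{\le N}$ for $N\gtrsim\lambda^3$ act as averages. Let $k_\kappa=\kappa^d\la\kappa\,\cdot\ra^{-10}$ on $\R^d$, $d\le4$. If the spectrum of $g$ lies in a ball of radius $\lesssim\kappa$, then
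\begin{equation}\label{lc}
|g|^2\lesssim k_\kappa*|g|^2.
\end{equation}

\begin{definition}
In the frame of $A$, let $\|\phi\|_{\mathcal T}^2$ be the infimum of
\[
\sup_{I\text{ interval}}\frac{\rho(I\times\R^3)}{|I|}+\|\partial_t\rho+\dv J\|_{\mathcal M(\R^4)}
\]
over Radon measures $\rho,J$ with $|\phi|^2\le\rho$ and $|J-V_*\rho|\le\rho/10$. Here $\|\cdot\|_{\mathcal M}$ is the total mass. Let
\[
\|\phi\|_{\mathcal Z}^2=\sup_{0<\kappa\le1}\kappa^{-\frac1{12}}\big\|k_\kappa*_z|\phi|^2\big\|_{L^2},
\]
\[
\|\phi\|_E=\|\phi\|_{\mathcal T}+\|\phi\|_{\mathcal Z},\qquad\|\phi\|_Y=\|\phi\|_E+\|\cL\phi\|_{L^2}.
\]
We write $E_A,Y_A$ when the block has to be named.
\end{definition}

The pairs $(\rho,J)$ form a convex cone. Hence $\|\cdot\|_E$ is a norm, and
\begin{equation}\label{convex}
\Big\|\Big(\sum|\phi_j|^2\Big)^{1/2}\Big\|_E^2\lesssim\sum\|\phi_j\|_E^2.
\end{equation}
This norm is translation invariant and monotone in $|\phi|$. By weak compactness of measures it is lower semicontinuous under locally uniform convergence. In particular averages are bounded on $E$. For admissible $\phi$ it controls the $L^\infty_tL^2_z$ norm and, by \eqref{lc}, the $L^4$ norm. If $\phi\in L^2$ has compact spectrum then $\|\phi\|_E<\infty$, as one sees by taking for $\rho$ a multiple of $k_1*|\phi|^2$.

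If a spatial multiplier $m$ has a purely imaginary symbol and kernel $k$, then
\begin{equation}\label{flux}
\begin{gathered}
m\phi\,\bar\psi+\phi\,\overline{m\psi}=\dv j_m(\phi,\psi),\\
j_m(\phi,\psi)=-\int\!\!\int_0^1k(h)\,h\,\phi(z-\sigma h)\,\bar\psi(z+(1-\sigma)h)\,d\sigma\,dh.
\end{gathered}
\end{equation}
Indeed, the left side is $\int k(h)[\phi(z-h)\bar\psi(z)-\phi(z)\bar\psi(z+h)]\,dh$.

\subsection{Waves in a slowly varying potential}

We work in the frame of one block. Fix small dyadic constants $c_1$ and $N_0$; the choice of $c_1$ is made in Lemma \ref{tri}. For $N\le N_0$ put
\[
\|\psi\|_{E,N}=\|\psi\|_E+N\|Q_{>c_1N}\psi\|_{L^2}\lesssim\|\psi\|_Y.
\]

\begin{definition}
A function $f$ is an \emph{$N$-source of size $F$} if $\|f\|_{L^2}\le NF$ and $|\la f,\psi\ra|\le F\|\psi\|_{E,N}$ for all admissible $\psi\in L^2$.

A real function $b=\sum_{N\le N_0}b^N$ is a \emph{potential of size $\epsilon$} if each $b^N$ has space-time spectrum in a ball of radius $O(N)$ about $0$, and $b^N\phi$ is an $N$-source of size $\epsilon N^{-5/6}\|\phi\|_Y$ for all admissible $\phi$.
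\end{definition}

Averages preserve sources. The difference $b^N(\cdot+h)-b^N$ is $\min(1,N|h|)$ times an average of $b^N$. Thus, if $R$ is a convolution with a Schwartz kernel in space or in space-time,
\begin{equation}\label{comm}
[R,b^N]\phi\ \text{ is an $N$-source of size }\lesssim\epsilon N^{1/6}\|\phi\|_Y.
\end{equation}
Also $\|b\phi\|_{L^2}\lesssim\epsilon\|\phi\|_Y$. Taking for $\phi$ the translates of a fixed function and using \eqref{lc}, we get $\|b\|_{L^\infty}\lesssim\epsilon$.

\begin{proposition}\label{lin}
Let $m$ be a spatial multiplier whose symbol is purely imaginary, is supported in $|\zeta-\zeta_*|\le1/2$, and has derivatives of size $O(1)$. Let $b$ be a potential of sufficiently small size $\epsilon$, and put $G=bm+mb$. Let $f^N$, $N\le N_0$, be $N$-sources of size $F_N$, and $F=\sum F_N$. Suppose that $\phi$ has spatial spectrum in $|\zeta-\zeta_*|\le r_0$, modulation at most $4$, finite $Y$ norm, and
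\[
(\cL+\nu)\phi=G\phi+\sum_Nf^N.
\]
If $\nu=0$, then $\|\phi\|_Y\lesssim\|\phi(0)\|_{L^2_z}+F$. If $\nu>0$ and $\phi\in L^2$, then $\|\phi\|_Y\lesssim F$, uniformly in $\nu$.
\end{proposition}

\begin{proof}
Write $Y=\|\phi\|_Y$ and $E_0=\|\phi(0)\|_{L^2_z}^2+FY$, omitting the first term if $\nu>0$. Clearly
\begin{equation}\label{Lphi}
\|\cL\phi\|_{L^2}\le\|(\cL+\nu)\phi\|_{L^2}\lesssim\epsilon Y+F.
\end{equation}

\emph{Step 1: the mass.} Let $R^N=2\re(f^N\bar\phi)$. Let $\vartheta_N=N^4\vartheta(N\cdot)$, where $\vartheta$ is a real even Schwartz function on $\R^4$ with integral $1$ and spectrum in a ball of radius $\ll c_1$. If $g\in C_c(\R^4)$ and $|g|\le1$, then $\psi=(\vartheta_N*g)\phi$ is admissible and $|\psi|\lesssim|\phi|$. Only $Q_{>c_1N/4}\phi$ contributes to $Q_{>c_1N}\psi$, so $\|\psi\|_{E,N}\lesssim Y$. By duality
\begin{equation}\label{creation}
\|\vartheta_N*R^N\|_{L^1}\lesssim F_NY.
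\end{equation}
For a time interval $I$ we have $\|1_I-\vartheta_N*1_I\|_{L^2_t}\lesssim N^{-1/2}$. With \eqref{creation} this gives $|\int_{I\times\R^3}R^N|\lesssim F_NY$. Since $G$ is skew-adjoint,
\begin{equation}\label{mass}
\sup_t\|\phi(t)\|_{L^2_z}^2+\nu\|\phi\|_{L^2}^2\lesssim E_0.
\end{equation}
For $\nu>0$ we have integrated from $t=-\infty$.

\emph{Step 2: the transport norm.} Subtract from $\omega$ its first order Taylor polynomial at $\zeta_*$, and cut off to $|\zeta-\zeta_*|\le2r_0$. The kernel of the remainder has first moment $O(r_0)$. Moreover $2\re(G\phi\,\bar\phi)=2\dv\re j_m(\phi,b\phi)$. Let $c_2$ be a small absolute constant. If $r_0$ and then $\epsilon$ are small, \eqref{flux} gives
\[
\partial_t|\phi|^2+\dv(V_*|\phi|^2+j)=\sum R^N-2\nu|\phi|^2,\qquad|j|\le c_2\,\pi_0*|\phi|^2,
\]
with a probability measure $\pi_0$.

We have $R^N=\vartheta_N*R^N+\dv_{t,z}(N^{-1}e_N*R^N)$, where $e_N$ is an $L^1$-normalized dilate of an integrable vector field. Also
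\[
N^{-1}|R^N|\le\frac{c_2F_N}F|\phi|^2+\frac F{c_2F_N}N^{-2}|f^N|^2,
\]
and the last terms have total integral $\lesssim F^2$. By \eqref{creation} and \eqref{mass} there are therefore vector fields on $\R^4$ and a probability measure $\pi$ with
\[
|\mathbf J_1-(1,V_*)|\phi|^2|\le Cc_2\,\pi*|\phi|^2,\qquad\|\mathbf J_2\|_{L^1}+\|\dv_{t,z}(\mathbf J_1+\mathbf J_2)\|_{L^1}\lesssim E_0+F^2.
\]
Let $\mathcal K=k_1*\sum_{n\ge0}2^{-n}\pi^{*n}$, with $k_1$ taken on $\R^4$, and put $(\rho,J)=\mathcal K*\mathbf J_1$ and $\rho_1=\mathcal K*|\phi|^2$. Since $\pi*\mathcal K\le2\mathcal K$,
\[
|(\rho,J)-(1,V_*)\rho_1|\le2Cc_2\rho_1.
\]
Thus $|J-V_*\rho|\le\rho/10$, and $\rho\sim\rho_1\gtrsim|\phi|^2$ by \eqref{lc}. Since $\mathcal K$ and $\nabla\mathcal K$ are integrable, the divergence of $(\rho,J)$ has $L^1$ norm $\lesssim E_0+F^2$. With \eqref{mass} we obtain
\begin{equation}\label{Tbound}
\|\phi\|_{\mathcal T}^2\lesssim E_0+F^2.
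\end{equation}

\emph{Step 3: the $\mathcal Z$ norm.} Let $\Phi=\phi(t,z_1)\phi(t,z_2)$. Decompose it by a smooth partition of unity in $d=\zeta_1-\zeta_2$, subordinate to balls $|d-d_0|\le c_0r$ with $|d_0|\sim r$. Here $r\lesssim r_0$ is dyadic, and there are boundedly many balls for each $r$. Each piece has the form
\[
\Psi=\int a(h)\,\tau_h\Phi\,dh,\qquad\tau_h\Phi=\Phi(t,z_1-h,z_2+h),\qquad\int|a(h)|\la rh\ra\,dh\lesssim1.
\]
The Hessian $H=\operatorname{diag}(6\xi_*,-2/\xi_*,-2/\xi_*)$ of $\omega$ at $\zeta_*$ is invertible. Put $s=-(z_1-z_2)\cdot Hd_0/|Hd_0|$. For $|d-d_0|\le2c_0r$ and $|\zeta_1+\zeta_2-2\zeta_*|\le2r_0$, Taylor's formula gives
\[
\Omega:=\omega(\zeta_1)+\omega(\zeta_2)=2\omega\big(\tfrac{\zeta_1+\zeta_2}2\big)+\text{const}+\tfrac12Hd_0\cdot d+q.
\]
The first two terms commute with functions of $s$. The third moves $s$ at speed $|Hd_0|\sim r$. The real symbol $q$ has size $O((c_0^2+r_0)r^2)$ and varies at scale $c_0r$ in $d$ and at scale $r_0$ in $\zeta_1+\zeta_2$. After a cutoff its kernel $k_q$ therefore satisfies
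\[
\int|k_q||s|\le C(c_0+r_0/c_0)r
\]
with $C$ absolute. We choose $c_0$, and then $r_0$, so that this is a small multiple of $r$.

Let $W=W_0(r(s-s_0))$, where $W_0$ increases from $0$ to $1$ and $W_0'$ is a Schwartz function with spectrum in $[-c_0/4,c_0/4]$. With $W'=\partial_sW$ and $T\ge1$, set
\[
\cJ=r\sup_{s_0}\int\chi_T^2\,W'|\Psi|^2\,dz_1dz_2dt<\infty.
\]
Differentiate $\int W|\Psi|^2dz_1dz_2$ in time and integrate against $\chi_T^2$. By \eqref{flux} the contribution of $q$ is a small multiple of $\cJ$, which we absorb. By \eqref{mass} the derivative of $\chi_T^2$ and the term containing $\nu$ contribute $O(E_0^2)$. Hence, with $f=\sum f^N$,
\[
\cJ\lesssim E_0^2+\sup_{s_0}\Big|\re\Big\la\int a(h)\,\tau_h\big((G\phi+f)\otimes\phi\big)dh,\ \chi_T^2W\Psi\Big\ra\Big|,
\]
plus a term with the two variables exchanged, which is treated identically.

Let $G_h$ be the operator $G$ with $b$ replaced by $b(t,z+h)$, and let $G_1$ be $G$ acting in $z_1$. Since $G_1\tau_h=\tau_hG_h$, the inner product equals
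\begin{equation}\label{two}
\la G_1\Psi,\chi_T^2W\Psi\ra+\int a(h)\big\la(G-G_h)\phi+f,\ \psi_h\big\ra\,dh,
\end{equation}
where
\[
\psi_h(t,z_1)=\chi_T^2\int(W\Psi)(t,z_1+h,z_2-h)\,\bar\phi(t,z_2)\,dz_2.
\]
We have $\|b(t,z_1)\Psi\|_{L^2}\lesssim\epsilon Y^2$, and $\|\chi_TW'\Psi\|_{L^2}\lesssim\cJ^{1/2}$ for all $s_0$. By \eqref{flux}, the real part of the first term in \eqref{two} is $O(\epsilon Y^2\cJ^{1/2})$.

The function $\psi_h\in L^2$ is admissible. By Cauchy--Schwarz in $z_2$, $|\psi_h|$ is bounded by $Y^2$ times an average of $|\phi|$, so $\|\psi_h\|_E\lesssim Y^3$. When $\cL$ is applied to $\psi_h$, it falls on $\chi_T^2$, or on one of the three factors $\phi$, or it produces the commutator $[\Omega(D),W]\Psi$. The bound for $k_q$ gives $\|\chi_T[\Omega(D),W]\Psi\|_{L^2}\lesssim r\cJ^{1/2}$. Therefore
\[
\|\psi_h\|_Y\lesssim Y^3+rY\cJ^{1/2}.
\]
Finally $(G-G_h)\phi$ can be estimated against $\psi_h$ as a sum of $N$-sources of total size
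\[
\lesssim\epsilon Y\sum_NN^{-5/6}\min(1,N|h|)\lesssim\epsilon Y\la h\ra^{5/6}.
\]
Altogether
\[
\cJ\lesssim E_0^2+\epsilon Y^2\cJ^{1/2}+(F+\epsilon r^{-5/6}Y)(Y^3+rY\cJ^{1/2}).
\]
This gives $\cJ\lesssim r^{-5/6}\Lambda$, where $\Lambda=E_0^2+(F+\epsilon Y)Y^3+F^2Y^2$.

Let $T\to\infty$. By \eqref{lc} in the variable $s$, the integral of $|\Psi|^2$ over time and over any hyperplane $s=s_0$ is $\lesssim r^{-11/6}\Lambda$. Now use either $k_\kappa(z_1-z_2)\lesssim\kappa^3\la\kappa s\ra^{-2}$, or Bernstein's inequality in the other two components of $z_1-z_2$. We get
\[
\int k_\kappa(z_1-z_2)|\Psi|^2\,dz_1dz_2dt\lesssim\min(\kappa,r)^2r^{-11/6}\Lambda.
\]
Since $k_\kappa*k_\kappa\lesssim k_\kappa$, summing the pieces gives
\[
\big\|k_\kappa*_z|\phi|^2\big\|_{L^2}\lesssim\Lambda^{1/2}\sum_r\min(\kappa,r)\,r^{-11/12}\lesssim\kappa^{1/12}\Lambda^{1/2}.
\]
Thus $\|\phi\|_{\mathcal Z}^4\lesssim\Lambda$. Combine this with \eqref{Lphi} and \eqref{Tbound}, and absorb $Y$ by Young's inequality.
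\end{proof}

Apply the proposition to $\chi_TS(t)g$ and let $T\to\infty$. This shows that $\|S(t)g\|_{E_A}\lesssim\|g\|_{L^2_z}$ when $g$ has spectrum in the support of $P_A$. Every $u_A$ of modulation $\lesssim N$ is a superposition $\int_{|\sigma|\lesssim N}e^{it\sigma}S(t)g_\sigma\,d\sigma$, so
\begin{equation}\label{transfer}
\|u_A\|_{E_A}\lesssim N^{1/2}\|u_A\|_{L^2}.
\end{equation}

\subsection{Bilinear estimates}

For a family $u$ of frequency $\lambda$ put
\[
[u]=\Big(\sum_A\|u_A\|_{E_A}^2\Big)^{\frac12}+\sum_{N\ge\lambda^3}N^{\frac12}\Big(\sum_A\|Q_Nu_A\|_{L^2}^2\Big)^{\frac12}.
\]

\begin{proposition}\label{bil}
Let $u$ and $w$ be families of frequencies $\mu\lesssim1$ and $\sim1$. Let $\mathcal E$ be any set of pairs of blocks with $1+|v_B-v_C|\sim L$. Then
\[
\Big\|\sum_{(B,C)\in\mathcal E}u_Bw_C\Big\|_{L^2}\lesssim\mu\,[u][w].
\]
If $w$ is a single function admissible for $C$, then $[w]$ can be replaced by $\|w\|_{E_C}$.
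\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{pair}
\|u_Bw_C\|_{L^2}\lesssim\mu^2L^{-1}\|u_B\|_{E_B}\|w_C\|_{E_C}.
\end{equation}
If $\mu\sim L\sim1$ this follows from the $L^4$ bounds. Otherwise $\mu\ll L$. Boost so that $v_B=0$. A boost by $c$ changes the $x$ component of a velocity $V$ to $V_x-c\cdot V_y-|c|^2$. Take densities for $u_B$ and $w_C$, mollify them, and integrate in $y$. We obtain $\partial_t\rho_i+\partial_xJ_i=\sigma_i$ with
\[
|J_1|\lesssim\mu^2\rho_1,\qquad-J_2\gtrsim L^2\rho_2.
\]
The derivative of $\iint_{x<x'}\rho_1(t,x)\rho_2(t,x')\,dx\,dx'$ is $\int(\rho_1J_2-J_1\rho_2)\,dx$ plus the terms with $\sigma_i$. Hence
\[
L^2\iint\rho_1\rho_2\,dx\,dt\lesssim\|u_B\|_{E_B}^2\|w_C\|_{E_C}^2.
\]
Remove the mollification by Fatou's lemma. Since $|\eta|\lesssim\mu^2$ on the spectrum of $u_B$, we have $\|u_B\|_{L^\infty_y}\lesssim\mu^2\|u_B\|_{L^2_y}$, and \eqref{pair} follows.

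Each $C$ is paired with $O(L^2/\mu^2)$ blocks $B$. So \eqref{pair} and Cauchy--Schwarz prove the last assertion.

For general $w$, suppose first that both families have modulation $\lesssim1$. Fix $B$ and boost so that $v_B=0$. If $L\gg1$, then on the spectrum of $u_Bw_C$ we have $\eta=\xi'v'+O(1)$ and $\tau=-\xi'|v'|^2+O(1)$, with $|\xi'|\sim1$ and $v'=v_C+O(1)$. Hence $v_C=-\tau\eta/|\eta|^2+O(1)$, and the products are almost orthogonal in $C$. If $L\sim1$ there are only boundedly many $C$. In both cases the sum is bounded by
\[
\mu^2L^{-1}\sum_B\|u_B\|_{E_B}\Big(\sum_{C:(B,C)\in\mathcal E}\|w_C\|_{E_C}^2\Big)^{\frac12}\lesssim\mu[u][w].
\]
Finally, write the high modulation parts $Q_Nu$ and $Q_Nw$ as superpositions of families $e^{it\sigma}S(t)g_\sigma$, and apply the case just proved to the free waves.
\end{proof}

If $\zeta_1+\zeta_2+\zeta_3=0$, then
\begin{equation}\label{res}
\frac{v_1-v_2}{\xi_3}=\frac{v_2-v_3}{\xi_1}=\frac{v_3-v_1}{\xi_2},\qquad\sum_j\omega(\zeta_j)=\xi_1\xi_2\xi_3\Big(3+\frac{|v_1-v_2|^2}{\xi_3^2}\Big).
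\end{equation}
We also note a consequence of the $\mathcal Z$ norm. Let $C,C'$ be close blocks of frequency $\sim1$, and let $g$ have spatial spectrum in $|\zeta|\lesssim\kappa\le1$ in the frame of $C$. Since $|k_\kappa*(\phi\psi)|^2\lesssim(k_\kappa*|\phi|^2)(k_\kappa*|\psi|^2)$,
\begin{equation}\label{Zuse}
\Big|\int g\phi\psi\Big|\lesssim\kappa^{1/12}\|g\|_{L^2}\|\phi\|_{E_C}\|\psi\|_{E_{C'}}.
\end{equation}

\begin{lemma}\label{tri}
Let $u_1$ have frequency $\mu\lesssim1$, let $u_2,u_3$ have frequencies $\sim1$, and let one of these families be in $L^2$. Assume that $1+|v_B-v_C|\sim L$ for all blocks $B$ of $u_1$ and $C$ of $u_2$. Put $M=\mu L^2$ and $I=|\int u_1u_2u_3|$.
\begin{enumerate}
\item[(a)] $I\lesssim\mu[u_1][u_2]\|u_3\|_{L^2}$ and $I\lesssim\mu[u_1][u_3]\|u_2\|_{L^2}$.
\item[(b)] $I\lesssim\min(1,\mu L)^{1/12}\|u_1\|_{L^2}[u_2][u_3]$.
\item[(c)] If $u_1$ has modulation $\le2c_1M$, then
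\begin{gather}
\|u_1Q_{\le c_1M}u_2\|_{L^2}\lesssim\mu[u_1][u_2],\label{lowmod}\\
I\lesssim\mu[u_1]\big([u_2]\|Q_{>c_1M}u_3\|_{L^2}+[u_3]\|Q_{>c_1M}u_2\|_{L^2}\big).\notag
\end{gather}
\end{enumerate}
Each of $u_2,u_3$ may be replaced by a single admissible function, with its $E$ norm in place of $[\,\cdot\,]$.
\end{lemma}

\begin{proof}
By \eqref{res}, blocks $B,C,C'$ of $u_1,u_2,u_3$ interact only if
\[
1+|v_B-v_{C'}|\sim L,\qquad1+|v_C-v_{C'}|\sim1+\mu L.
\]
So (a), and (b) for $\mu L\ge1$, follow from Proposition \ref{bil}. For $\mu L<1$, (b) follows from \eqref{Zuse} and Cauchy--Schwarz over close pairs $C,C'$.

If $M\ge1$, then $Q_{\le c_1M}$ is an average on each block of $u_2$, and \eqref{lowmod} follows from Proposition \ref{bil}. If $M<1$, the products of $u_1$ with the blocks of $u_2$ are almost orthogonal, so we may consider one block and work in its frame. There $u_1$ has space-time spectrum of size $O(M)$. The symbol of $Q_{\le c_1M}$, cut off near the block, has derivatives of order $j$ bounded by $O(M^{-j})$. It is thus a bounded multiplier on $L^2$ with any translate of the weight $k_M$ on $\R^4$; after rescaling, this is the boundedness on $H^{-5}$ of multiplication by a $C^5$ function. By \eqref{lc},
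\[
\int|u_1Q_{\le c_1M}u_2|^2\lesssim\int(k_M*|u_1|^2)|u_2|^2\lesssim\sup_{h\in\R^4}\|u_1\,u_2(\cdot+h)\|_{L^2}^2.
\]
This proves \eqref{lowmod}.

The sum of the $\omega(\zeta_j)$ in \eqref{res} has size $\sim M$. If $c_1$ is small, the integral therefore vanishes when all three modulations are $\le2c_1M$. Consequently
\[
\int u_1u_2u_3=\int u_1(Q_{>c_1M}u_2)u_3+\int u_1(Q_{\le c_1M}u_2)Q_{>c_1M}u_3,
\]
and (c) follows from (a) and \eqref{lowmod}.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection{The function spaces}\label{spaces}

Let $2\le p\le3$ and
\[
\theta=1-\tfrac2p,\qquad\beta=\max(\theta,\tfrac1{30})\le\tfrac13,\qquad\delta=\tfrac{1-3\beta}2,\qquad\gamma_1=\tfrac{11}{24}.
\]
Thus $\delta>0$ exactly when $p<3$. The exponent $\gamma$ will be $\beta$ for solutions and $\gamma_1$ for differences. For a family $F$ of frequency $\lambda$ and $K\ge1$ put
\[
\|F\|_K=\Big\|\Big(\sum_{v_A\in D}\|F_A\|_{L^2}^2\Big)^{\frac12}\Big\|_{l^p_D},
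\]
where $D$ runs over the dyadic squares of side $K\lambda$. If $K\le K'$, then $\|F\|_K\le\|F\|_{K'}\lesssim(K'/K)^\theta\|F\|_K$. Define
\begin{gather*}
\|F\|_{H^\gamma_\lambda}=\sup_{K\ge1}\lambda^{-\frac32}K^{-2\gamma}\|Q_{\le K^2\lambda^3}F\|_K,\\
\|u\|_{X^\gamma_\lambda}=\big\|\,\|u_A\|_{E_A}\big\|_{l^p_A}+\|\cL u_\lambda\|_{H^\gamma_\lambda},\\
\cU^\gamma_\lambda(u)=\sum_{\mu\le\lambda}\Big(\frac\mu\lambda\Big)^{\delta(\gamma)}\mu^{\frac12}\|u\|_{X^\gamma_\mu},\qquad\|u\|_X=\sup_\lambda\cU_\lambda^\beta(u).
\end{gather*}
Here $A$ runs over the blocks of frequency $\lambda$, $\delta(\beta)=\delta$, and $\delta(\gamma_1)=-\frac38$. In both cases $\delta(\gamma)\le\min(\delta,1-3\gamma)$. The numbers $\lambda^{1/2}\|u\|_{X^\gamma_\lambda}$ are scale invariant. The norm of $X$ is equivalent to their supremum if $p<3$, and it is their sum if $p=3$.

For $\lambda=1$, dyadic summation in the modulation, \eqref{transfer} and $0<\gamma<\frac12$ give
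\begin{align}
\|Q_{>N}u\|_K&\lesssim N^{-1}\la N\ra^\gamma\|\cL u\|_{H_1^\gamma}\qquad(K^2\lesssim\la N\ra),\label{high}\\
\big\|\,\|Q_{>1}u_A\|_{E_A}\big\|_{l^p_A}&\lesssim\|\cL u\|_{H^\gamma_1},\label{highE}\\
\big\|[u_D]\big\|_{l^p_D}&\lesssim K^\theta\|u\|_{X_1^\gamma}\qquad(D\text{ of side }K),\label{square}\\
\Big\|\int_{t'}^tS(-s)F_A(s)\,ds\Big\|_{l^p_AL^2_z}&\lesssim|t-t'|^{\frac12-\gamma}\|F\|_{H_1^\gamma}\qquad(|t-t'|\le1).\label{holder}
\end{align}
Finally, let $\|F\|_{\Sigma_\lambda}$ be the $l^p_A$ norm of the least sizes of the functions $Q_{\le\lambda^3}F_A$ as $N_0$-sources. Each is taken in the frame of $A$, with $F$ transforming like $\cL u$.

\subsection{The quadratic term}\label{quadratic}

Fix $\lambda$. Two dyadic squares of side $L\lambda$, $L\ge1$, are \emph{related} if their parents touch and, when $L>1$, they do not touch each other. The products of related squares partition $\R^2\times\R^2$, and $\lambda+|v-v'|\sim L\lambda$ on them. For a block $A$, let $u_{\mu,L}^{A,\lambda}$ be the sum of the $u_B$ of frequency $\mu$ such that $v_A,v_B$ lie in related squares of side $L\lambda$. For $A$ of frequency $\lambda$ and $c=2^{-10}$ define
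\begin{align*}
\cN^{lh}(u,w)_A&=\sum_{\mu\le c\lambda}\sum_LP_A\partial_x\big(u^{A,\lambda}_{\mu,L}\,w\big),\\
\cN^{hh}(u,w)_A&=\frac12\sum_{\lambda_1,\lambda_2>c\lambda}\sum_LP_A\partial_x\big(u_{\lambda_1}w^{A,\lambda_2}_{\lambda_2,L}+w_{\lambda_1}u^{A,\lambda_2}_{\lambda_2,L}\big),\\
\cN(u,w)&=\cN^{lh}(u,w)+\cN^{lh}(w,u)+\cN^{hh}(u,w).
\end{align*}
Each term involves finitely many blocks, and only $\lambda_1\sim\lambda_2$ contributes. If $u,w\in L^\infty_tL^2_z$, then $\cN(u,w)_A=P_A\partial_x(uw)$. We call $u\in X$ a \emph{solution} if $\cL u_A=-\cN(u,u)_A$ for all $A$.

We single out the slowly varying part of the low frequencies. For $A$ of frequency $1$ write $u_{\mu,L}=u^{A,1}_{\mu,L}$ and
\[
b^N_A=b_0^N+b_1^N,\qquad b_0^N=\sum_{\mu L^2=N}Q_{\le c_1N}u_{\mu,L},\qquad b_1^N=\sum_{\mu L^2\le N}Q_{c_1N}u_{\mu,L}.
\]
Then
\[
b_A=\sum_{N\le N_0}b_A^N=\sum_{\mu L^2\le N_0}Q_{\le2c_1N_0}u_{\mu,L}.
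\]
In the frame of $A$ the spectrum of $b_A^N$ has size $O(N)$. If $u$ is real, so is $b_A^N$. For other frequencies we define $b_A$ by scaling.

\begin{proposition}\label{non}
Let $\gamma\in\{\beta,\gamma_1\}$, and put $\kappa(\beta)=2\beta$, $\kappa(\gamma_1)=1$.
\begin{enumerate}
\item If $A$ has frequency $1$, $C$ is close to $A$, and $\phi$ is admissible for $C$, then $b_A^N\phi$ is an $N$-source for $A$ of size $\lesssim N^{-5/6}\cU_N^\gamma(u)\|\phi\|_{Y_C}$.
\item With $\cN^{slow}_A=P_A\partial_x(b_Aw)$,
\[
\|\cN^{lh}(u,w)\|_{H^\beta_\lambda}+\|\cN^{lh}(u,w)-\cN^{slow}\|_{\Sigma_\lambda}\lesssim\cU^\gamma_\lambda(u)\sum_{\lambda'\sim\lambda}\|w\|_{X^{\gamma_1}_{\lambda'}}.
\]
\item We have
\[
\mu^{\frac12}\|\cN^{hh}(u,w)\|_{H^\gamma_\mu\cap\Sigma_\mu}\lesssim\sum_{\lambda_1\sim\lambda_2\gtrsim\mu}\Big(\frac\mu{\lambda_1}\Big)^{\kappa(\gamma)}\lambda_1\|u\|_{X_{\lambda_1}^{\gamma_1}}\|w\|_{X_{\lambda_2}^{\gamma_1}}.
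\]
\item For $u,w\in X$ the series converge absolutely in $H^{\gamma_1}_\lambda$. The convergence is uniform on bounded subsets of $X$ on which $\cU^\beta_\lambda(\cdot)\lambda^\delta\to0$ uniformly as $\lambda\to0$. The last condition is automatic if $p<3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Scale the high frequency to $1$. Let $U_\mu=\mu^{1/2}\|u\|_{X^\gamma_\mu}$ and $M=\mu L^2$. For a square $D$ of side $L$, the rescaled forms of \eqref{square} and \eqref{high} give
\begin{equation}\label{low}
\begin{gathered}
\mu[u_{\mu,D}]\lesssim\mu^{\frac12}(L/\mu)^\theta U_\mu\le\mu^\delta M^{\frac\beta2}U_\mu,\\
\|Q_{>N}u_{\mu,D}\|_{L^2}\lesssim\mu^{1-3\gamma}N^{\gamma-1}U_\mu\qquad(N\gtrsim M).
\end{gathered}
\end{equation}

(1) By \eqref{low},
\[
\sum_{\mu L^2=N}\mu[Q_{\le c_1N}u_{\mu,L}]\lesssim N^{\frac12-\beta}\cU_N^\gamma\le N^{\frac16}\cU_N^\gamma.
\]
The claim for $b_0^N$ now follows from Proposition \ref{bil} and Lemma \ref{tri}(c). For fixed $\mu$, the slopes in $b_1^N$ lie in $O(1)$ squares of side $\sim(N/\mu)^{1/2}$, so
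\begin{equation}\label{bone}
\|b_1^N\|_{L^2}\lesssim N^{-2\gamma}\cU_N^\gamma.
\end{equation}
Bernstein's inequality gives $\|b_1^N\phi\|_{L^2}\lesssim N^{3/2-2\gamma}\cU_N^\gamma\|\phi\|_{L^\infty L^2}$. The pairing with $\psi$ is bounded by \eqref{Zuse}. Both bounds suffice, because $2\gamma-\frac1{12}\le\frac56$.

(2) Normalize $\sum_{\lambda'\sim1}\|w\|_{X^{\gamma_1}_{\lambda'}}=1$, and let $F_{\mu,L}$ be the term of $\cN^{lh}$ with indices $\mu,L$. Split the output into dyadic squares $D'$ of side $K'\sim\la M\ra^{1/2}$, with $K'\le L$. The part of $F_{\mu,L}$ in $D'$ involves $O(1)$ squares of side $L$ for $u$. By \eqref{res} and $\mu L\lesssim K'$, it involves only $O(1)$ squares of side $K'$ near $D'$ for $w$. Lemma \ref{tri}(a), \eqref{square} and \eqref{low} give
\begin{equation}\label{LH1}
\|F_{\mu,L}\|_K\lesssim\mu^\delta M^{\frac\beta2}K^\beta U_\mu\qquad(K^2\gtrsim\la M\ra),
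\end{equation}
first for $K=K'$ and then for the other $K$.

Next let $M>N_0$, and let $\psi\in L^2$ be a family of modulation $\le c_1M$. Use Lemma \ref{tri}(c) for $Q_{\le c_1M}u$ and Lemma \ref{tri}(b) for $Q_{>c_1M}u$. With \eqref{high}, \eqref{square}, \eqref{low} and H\"older's inequality in $D'$, we obtain
\begin{equation}\label{LH2}
\begin{split}
|\la F_{\mu,L},\psi\ra|&\lesssim\big(\mu^\delta M^{\frac\beta2}M^{\gamma_1-1}+\mu^{1-3\gamma}M^{\gamma-1}M^{\frac\beta2}\big)U_\mu\big\|[\psi_{D'}]\big\|_{l^{p'}}\\
&\lesssim\mu^{\delta(\gamma)}M^{\frac{\beta-1}2}U_\mu\big\|[\psi_{D'}]\big\|_{l^{p'}}.
\end{split}
\end{equation}
If $\psi$ has modulation $\lesssim K^2$, then $[\psi_{D'}]\lesssim K\|\psi_{D'}\|_{L^2}$ by \eqref{transfer}. By duality, and since $p'\le2$,
\begin{equation}\label{LH3}
\|Q_{\le K^2}F_{\mu,L}\|_K\lesssim\mu^{\delta(\gamma)}KM^{\frac{\beta-1}2}U_\mu\qquad(M\gg K^2).
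\end{equation}
Summing \eqref{LH1} over $M\lesssim K^2$ and \eqref{LH3} over $M\gg K^2$ gives $K^{2\beta}\mu^{\delta(\gamma)}U_\mu$. This proves the $H_1^\beta$ bound.

For the $\Sigma_1$ bound we test with $\psi_A=P_AQ_{\le1}g_A$, where $g_A$ is admissible. Let $n_A$ denote either $\|g_A\|_{E,N_0}$ or $\|g_A\|_{L^2}$; the two choices give the two conditions in the definition of a source. Normalize $\|n_A\|_{l^{p'}}=1$. Then
\[
[\psi_D]+\|Q_{>c_1N_0}\psi_D\|_{L^2}\lesssim\Big(\sum_{v_A\in D}n_A^2\Big)^{\frac12}.
\]
The terms with $M\gg1$ are summable by \eqref{LH2}. If $N_0<M\lesssim1$, use \eqref{LH2} for $Q_{\le c_1M/2}\psi$ and \eqref{LH1} for the rest of $\psi$. If $M\le N_0$, what remains after subtracting $\cN^{slow}$ has the low frequency factor $\sum_{\mu L^2\le N_0}Q_{>2c_1N_0}u_{\mu,L}$. Its $L^2$ norm is $\lesssim\cU_1^\gamma$ by \eqref{low}, and we place the other two factors in $L^4$.

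(3) Normalize both high frequency factors, and let $F_L$ be the term with index $L$ and output frequency $\mu\lesssim1$. For output slopes in a square $D$ of side $L$, both factors have slopes within distance $O(L)$ of $D$. We apply Lemma \ref{tri} with the test function in the role of $u_1$. The sum over $D$ is handled by $l^p\cdot l^p\subset l^2$. Part (b) and \eqref{square} give
\begin{equation}\label{HH1}
\|F_L\|_{L^2}\lesssim\mu\min(1,\mu L)^{\frac1{12}}L^{2\beta}.
\end{equation}
By \eqref{high} and $\la M\ra\lesssim L^2$,
\[
\|Q_{>c_1M}w\|_L\lesssim L^\beta M^{-1}\la M\ra^{\gamma_1-\frac\beta2}\lesssim L/M,
\]
and likewise for $u$. So for $\psi$ of modulation $\le c_1M$, part (c) gives
\begin{equation}\label{HH2}
|\la F_L,\psi\ra|\lesssim\mu L^{\beta-1}\big\|[\psi_D]\big\|_{l^2_D}.
\end{equation}
Use \eqref{HH1} for $L\lesssim K\mu$, and \eqref{HH2} with \eqref{transfer} for $L\gg K\mu$. Then
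\[
\mu^{-1}K^{-2\gamma}\Big\|Q_{\le K^2\mu^3}\sum_LF_L\Big\|_{L^2}\lesssim\mu^{2\gamma}\sup_{L\ge1}L^{2\beta-2\gamma}\min(1,\mu L)^{\frac1{12}}+\mu^{\frac32}K^{1-2\gamma}\la K\mu\ra^{\beta-1}.
\]
The second term is $\lesssim\mu^{2\gamma+1/2}$. The first is $\lesssim\mu^{2\beta}$ if $\gamma=\beta$. If $\gamma=\gamma_1$ it is $\lesssim\mu^{2\gamma_1+1/12}=\mu$, because $2\gamma_1-2\beta\ge\frac14$. This proves the $H^\gamma_\mu$ bound.

For the $\Sigma_\mu$ bound we test as in (2). Estimate \eqref{HH2} applies directly unless $M\lesssim\mu^3$, that is, unless $\mu\sim L\sim1$. In that case we split $\psi$ as before and use \eqref{HH1} as well. The result is $\|\sum_LF_L\|_{\Sigma_\mu}\lesssim\mu$.

(4) The same estimates, applied to single terms, give
\[
\|F_{\mu,L}\|_{H_1^{\gamma_1}}\lesssim\mu^{\delta(\gamma)}U_\mu\min(M,M^{-1})^{\frac1{60}},\qquad\mu^{\frac12}\|F_L\|_{H_\mu^{\gamma_1}}\lesssim\mu^{\frac{11}{12}}L^{-\frac14}.\qedhere
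\]
\end{proof}

\subsection{A priori estimates and existence}\label{exist}

Let $\Pi$ be a real even multiplier with $0\le\Pi\le1$, compactly supported in $\{\xi\ne0\}$, and satisfying $|\partial^\alpha_{\xi,v}\Pi|\le C_\alpha|\xi|^{-|\alpha|}$ with fixed constants. Then $\Pi$ is an average on each block. Consider the approximate equation
\begin{equation}\label{approx}
\cL u=-\chi_T\,\Pi\,\partial_x\big((\Pi u)^2\big),\qquad u(0)=\Pi u_0,
\end{equation}
where $T\ge\lambda^{-3}$ for every frequency $\lambda$ of a block meeting the support of $\Pi$. This is an ordinary differential equation in $L^2_z$. It conserves the norm, so it has a global real solution.

\begin{proposition}\label{apriori}
The following holds for sufficiently small $\epsilon$.
\begin{enumerate}
\item If $u$ solves \eqref{approx} and $\|u\|_X\le\epsilon$, then $U_\lambda=\lambda^{1/2}\|u\|_{X_\lambda^\beta}$ satisfies
\[
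U_\lambda\lesssim d_\lambda(u_0)+\epsilon\sum_{\lambda'\gtrsim\lambda}(\lambda/\lambda')^{2\beta}U_{\lambda'}.
\]
\item Let $a$ be real with $\|a\|_X\le\epsilon$. Suppose that $(\cL+1)w=-\cN(a,w)$, that every $w_A$ is in $L^2$, that $W_\lambda=\lambda^{1/2}\|w\|_{X^{\gamma_1}_\lambda}$ is bounded, and that $\cU_1^{\gamma_1}(w)<\infty$. Then
\[
W_\lambda\lesssim\epsilon\sum_{\mu\le\lambda}(\lambda/\mu)^{\frac56}W_\mu+\epsilon\sum_{\lambda'\gtrsim\lambda}(\lambda/\lambda')W_{\lambda'}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Scale to $\lambda=1$. In (2) this replaces $\cL+1$ by $\cL+\nu$ with some $\nu>0$.

(1) Put $a=\chi_T\Pi u$. Multiplication by $\chi_T$ shifts the modulation by at most $1/T$, and $\|\chi_T'\|_{L^2_t}\lesssim T^{-1/2}$. Hence $\|a\|_{X_\lambda^\beta}\lesssim\|u\|_{X_\lambda^\beta}$ for all $\lambda$. The equation is
\[
\cL u=-\Pi\big(2\cN^{lh}(a,\Pi u)+\cN^{hh}(a,\Pi u)\big).
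\]
Proposition \ref{non} bounds $\|\cL u\|_{H_1^\beta}$ as required. By \eqref{highE} it remains to estimate the functions $\phi=Q_{\le1}u_A$.

Work in the frame of $A$. By Proposition \ref{non}(1), the function $b=b_A$ formed from $a$ is a potential of size $O(\epsilon)$. Let $R=Q_{\le1}P_A\Pi\partial_x$, and let $\tilde u=\sum_CQ_{\le4}\Pi u_C$, summed over the blocks close to $A$. Let $m$ be $-\Pi^2\partial_x$, cut off near the block. The slow part of $\cL\phi$ is
\[
-2R(b\tilde u)=2bm\phi-2[R,b]\tilde u=(bm+mb)\phi-[m,b]\phi-2[R,b]\tilde u.
\]
As in \eqref{comm}, the commutators are sums of $N$-sources of size $\lesssim\epsilon N^{1/6}\sum_C\|Q_{\le4}u_C\|_{Y_C}$. The rest of $\cL\phi$ is an $N_0$-source, by Proposition \ref{non}(2) and (3). Apply Proposition \ref{lin} and take the $l^p$ norm in $A$. The difference $\phi(0)-u_A(0)$ is controlled by \eqref{highE}.

(2) The multiplier $\cL(\cL+\nu)^{-1}$ is bounded by $1$, so $\|\cL w\|_{H_1^{\gamma_1}}\le\|\cN(a,w)\|_{H_1^{\gamma_1}}$. We treat $\cN^{lh}(a,w)$ and $\cN^{hh}(a,w)$ as in (1), now with $\gamma_1$ in Proposition \ref{non}(3). The whole of $\cN^{lh}(w,a)$ is treated as a source. By Proposition \ref{non}(1) and (2), its total size in $l^p_A$ is
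\[
\lesssim\epsilon\sum_{N\le1}N^{-\frac56}\cU_N^{\gamma_1}(w)\lesssim\epsilon\sum_{\mu\le1}\mu^{-\frac56}W_\mu.
\]
Now apply the second case of Proposition \ref{lin}.
\end{proof}

Under the assumptions of part (1), a Neumann series gives
\begin{equation}\label{env}
U_\lambda\lesssim\tilde d_\lambda:=\sum_{\lambda'}\min(\lambda/\lambda',\lambda'/\lambda)^\beta d_{\lambda'}(u_0).
\end{equation}
By \eqref{small} this implies $\|u\|_X\lesssim\varepsilon$, which improves the assumption if $\varepsilon\ll\epsilon$. For fixed $\Pi$ and $T$, the $X$ norm is bounded by a multiple of $\|u(0)\|_{L^2_z}+\|\cL u\|_{L^1_tL^2_z\cap L^2}$. Hence the solution of \eqref{approx} with datum $s\Pi u_0$ depends continuously on $s\in[0,1]$ in $X$. By a continuity argument, \eqref{env} holds for all solutions of \eqref{approx} whose data satisfy \eqref{small}.

Choose $\Pi_n$ equal to $1$ on sets exhausting $\{\xi\ne0\}$, and let $T_n\to\infty$. The blocks $u_A^n$ of the approximate solutions are bounded in $L^\infty L^2$, have compact spatial spectrum, and are equicontinuous by \eqref{holder}. Along a subsequence they all converge locally uniformly. The limit $u$ satisfies \eqref{env} by lower semicontinuity. Each term of the series for $\cN$ converges locally uniformly, and the tails are uniformly small by Proposition \ref{non}(4) and \eqref{env}. So $u$ is a solution with datum $u_0$.

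Since $\|\tilde d\|_{l^q}\lesssim\|u_0\|_{l^ql^pL^2}$, \eqref{holder} and \eqref{env} show that $u$ is bounded and continuous with values in $l^ql^pL^2$. If $u_0\in L^2_z$, then $u\in L^\infty L^2$, because the approximations conserve the $L^2_z$ norm.

\subsection{Uniqueness}

Let $u,u'$ be real solutions with the same datum and with $X$ norms at most $\epsilon/2$. By the reflection symmetry it suffices to prove $u=u'$ for $t>0$. Put
\[
g(t)=e^{-t}1_{t>0},\qquad a=u+u',\qquad w=g\,(u-u').
\]

Since $|\hat g(\tau)|\lesssim1/|\tau|$, the operator $Q_{\le N}\,g\,Q_{N'}$ has norm $\lesssim(N/N')^{1/2}$ on $L^2$ for $N'\ge8N$. As $\gamma<\frac12$, multiplication by $g$ is therefore bounded on $H_\lambda^\gamma$, uniformly in $\lambda$. Since $u-u'$ vanishes at $t=0$ and $\cN$ is symmetric, Proposition \ref{non}(4) gives
\[
(\cL+1)w=g\,\cL(u-u')=-\cN(a,w).
\]
Each $w_A$ is in $L^2$. The first equality and $|w_A|\le|u_A-u'_A|$ show that $W_\lambda=\lambda^{1/2}\|w\|_{X^{\gamma_1}_\lambda}$ is bounded.

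We first show that $W_\lambda$ decays at low frequency. If $\lambda\le1$ and $(\cL+1)w_\lambda=F_1+F_2$, then
\begin{equation}\label{damp}
\|w\|_{X_\lambda^{\gamma_1}}\lesssim\lambda^{3(\gamma_1-\beta)}\|F_1\|_{H_\lambda^\beta}+\|F_2\|_{H_\lambda^{\gamma_1}}.
\end{equation}
Indeed, $\cL(\cL+1)^{-1}$ is bounded by $\min(1,2N)$ at modulation $\le2N$, which gives the bound for $\cL w_\lambda$. The part of $w_A$ with high modulation is then controlled by \eqref{highE}. For the remaining part, \eqref{transfer} gives $\|Q_{\le\lambda^3}w_A\|_{E_A}\lesssim\lambda^{3/2}\|Q_{\le\lambda^3}(F_1+F_2)_A\|_{L^2}$.

Taking $F_1=g\cL(u-u')$ and $F_2=0$, and recalling $\delta(\gamma_1)=1-3\gamma_1$, we get
\[
\cU_1^{\gamma_1}(w)\lesssim\sum_{\mu\le1}\mu^{2\delta}\mu^{\frac12}\|u-u'\|_{X^\beta_\mu}<\infty.
\]
Next take for $F_1$ the two terms $\cN^{lh}$ and for $F_2$ the term $\cN^{hh}$. Since $3(\gamma_1-\beta)\ge\frac38$, Proposition \ref{non} gives
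\begin{equation}\label{lowit}
W_\lambda\lesssim\lambda^{\frac38}\,\cU_\lambda^{\gamma_1}(w)+\epsilon\sum_{\lambda'\gtrsim\lambda}(\lambda/\lambda')W_{\lambda'}\qquad(\lambda\le1).
\end{equation}
If the first term is $O(\lambda^s)$ with $0<s\le\frac9{10}$, then $W_\lambda=O(\lambda^s)$. To see this, absorb the sum in $\sup_\lambda W_\lambda/\max(\lambda,\lambda_0)^s$, which is finite, and let $\lambda_0\to0$. Now $\cU^{\gamma_1}_\lambda(w)\le\lambda^{3/8}\cU_1^{\gamma_1}(w)$, so $W_\lambda=O(\lambda^{3/4})$. This implies $\cU_\lambda^{\gamma_1}(w)=O(\lambda^{3/4})$, and a second use of \eqref{lowit} shows that
\[
\mathcal W=\sup_\lambda\lambda^{-9/10}W_\lambda<\infty.
\]
Since $\frac56<\frac9{10}<1$, Proposition \ref{apriori}(2) gives $\mathcal W\lesssim\epsilon\mathcal W$. Hence $w=0$.

\subsection{Continuous dependence}

Translations and boosts change $d_\lambda(u_0)$ by at most a fixed factor, and they preserve the class of equations \eqref{approx}. After decreasing $\varepsilon$, uniqueness shows that the solution map commutes with them.

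Let $u_0^n\to u_0$ in $l^ql^pL^2$, all these data satisfying \eqref{small}. We claim that for every $\lambda$ and $T$,
\begin{equation}\label{unif}
\sup_{A\text{ of frequency }\lambda}\|u_A^n-u_A\|_{L^\infty([-T,T]\times\R^3)}\to0.
\end{equation}
If not, there are blocks $A_n$ and points $(t_n,z_n)$ at which the difference stays bounded below along a subsequence. Choose compositions $g_n$ of a boost and a spatial translation which move $A_n$ into a fixed finite set of blocks and $(t_n,z_n)$ to $(t_n,0)$. Along a further subsequence, $g_nu_0^n$ and $g_nu_0$ converge weakly in each block, and they have the same limit. By the compactness argument of Section \ref{exist}, we may assume that $g_nu^n$ and $g_nu$ converge locally uniformly in each block to small solutions with this datum. The two limits agree by uniqueness, which is a contradiction.

A fixed term in the series for $\cN(u,u)_A$ is a sum of boundedly many expressions $P_A\partial_x(u_Bu_C)$, with $v_B,v_C$ at bounded distance from $v_A$. Write
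\[
u_B^nu_C^n-u_Bu_C=(u_B^n-u_B)u_C^n+u_B(u_C^n-u_C).
\]
By \eqref{unif} this term converges in $l^p_AL^\infty([-T,T];L^2_z)$. The tails of the series are uniformly small in $H_\lambda^{\gamma_1}$. Duhamel's formula and \eqref{holder} now give $\sup_{|t|\le T}d_\lambda(u^n(t)-u(t))\to0$ for each $\lambda$. The envelopes in \eqref{env} converge in $l^q$, so $u^n\to u$ in $C([-T,T];l^ql^pL^2)$. This completes the proof of Theorem \ref{main}.

\section{Regularity of the flow map and ill-posedness}\label{last}

\subsection{Analyticity and scattering in $l^1l^2L^2$}

We prove Theorem \ref{smooth}(1). Now $\theta=0$ and $\beta=\frac1{30}$. Let
\[
\|u\|_{\tilde X_\lambda}=\|u\|_{X^\beta_\lambda}+\Big\|\sup_{N\le\lambda^3}N^{\frac12}\|Q_{>N}u_A\|_{L^2}\Big\|_{l^2_A},\qquad\|u\|_{\tilde X}=\sum_\lambda\lambda^{\frac12}\|u\|_{\tilde X_\lambda}.
\]
We show that
\begin{equation}\label{duh}
\Big\|\int_0^tS(t-s)\cN(u,w)\,ds\Big\|_{\tilde X}\lesssim\|u\|_{\tilde X}\|w\|_{\tilde X},
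\end{equation}
and that each block of this integral, multiplied by $S(-t)$, converges in $L^2_z$ as $t\to\pm\infty$. The contraction principle then gives an analytic solution map. It is the map of Theorem \ref{main} by uniqueness, and scattering follows by dominated convergence.

Take $A$ of frequency $1$. The part $Q_{>1}\cN_A$ is handled by the $H^\beta_1$ bounds of Proposition \ref{non} and by \eqref{highE}. We shall write $Q_{\le1}\cN_A$ as an absolutely convergent sum of functions of two types, all with spatial spectrum in the support of $P_A$ and modulation at most $2$.

A function $f$ is of the first type, with size $F$, if it has modulation $\gtrsim N$ and $\|f\|_{L^2}\le N^{1/2}F$. Then $\cL^{-1}f$ obeys the required bounds by \eqref{transfer}, and it tends to $0$ in $L^2_z$ as $|t|\to\infty$. The Duhamel integral differs from it by a free wave.

A function $f\in L^2$ is of the second type, with size $F$, if $|\la f,\psi\ra|\le F\|\psi\|_E$ for all admissible $\psi\in L^2$. By \eqref{transfer}, $\|Q_{\le N}f\|_{L^2}\lesssim N^{1/2}F$. This gives the modulation bound for its Duhamel integral, and shows that $f$ is an $N_0$-source of size $O(F)$. Proposition \ref{lin}, applied to $\chi_Tf$ with $T\to\infty$, gives the $E$ bound. Testing with $\sum_j1_{I_j}S(t)g_j$ for disjoint intervals $I_j$, and using \eqref{convex}, we get
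\[
\sum_j\Big\|\int_{I_j}S(-t)f\,dt\Big\|_{L^2_z}^2\lesssim F^2.
\]
Hence the limits at $\pm\infty$ exist.

An $N_0$-source splits at modulation $c_1N_0/2$ into one function of each type. By Proposition \ref{non} only the slow terms remain. Let $\tilde w$ be the sum of $Q_{\le4}w_C$ over the blocks close to $A$, and let $y_A$ be the sum over these blocks of $\|w_C\|_{E_C}+\sup_{N\le1}N^{1/2}\|Q_{>N}w_C\|_{L^2}$. Put $f_i^N=Q_{\le1}P_A\partial_x(b_i^N\tilde w)$.

By \eqref{Zuse} and \eqref{bone}, $f_1^N$ is of the second type with size $\lesssim N^{1/60}\|u\|_{\tilde X}y_A$. Let
\[
e_N=\sum_{\mu\le N}(\mu/N)^{1/2}\mu^{1/2}\|u\|_{X^\beta_\mu},\qquad\text{so that}\quad\sum_Ne_N\lesssim\|u\|_{\tilde X}.
\]
Since $\theta=0$, \eqref{low} and Proposition \ref{bil} give $\|f_0^N\|_{L^2}\lesssim N^{1/2}e_Ny_A$. Thus $Q_{>c_1N}f_0^N$ is of the first type with size $\lesssim e_Ny_A$. By \eqref{res}, only $Q_{>c_1N}\tilde w$ contributes to $Q_{\le c_1N}f_0^N$. Applying \eqref{lowmod} to the test function, we find
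\[
|\la Q_{\le c_1N}f_0^N,\psi\ra|\lesssim N^{\frac12}e_N\|\psi\|_E\|Q_{>c_1N}\tilde w\|_{L^2}\lesssim e_Ny_A\|\psi\|_E.
\]
Summing over $N$, then in $l^2_A$, and then over $\lambda$ proves \eqref{duh}.

\subsection{Failure of smoothness for $p=2$ and $q>1$}

We use the standard energy method, which needs only that $S(t)$ is unitary on Sobolev spaces. It gives a unique solution in $C([-T,T];H^4)$, the \emph{classical solution}, with $T\gtrsim\|u_0\|_{H^4}^{-1}$. The same estimates hold for \eqref{approx}, so on this interval the solution of Theorem \ref{main} is the classical one. Put
\[
B_t(f,g)=\int_0^tS(-s)\partial_x\big(S(s)f\,S(s)g\big)\,ds.
\]
If $\hat f\in C_c^\infty(\{\xi\ne0\})$, the solution with datum $\sigma f$ equals $S(t)(\sigma f-\sigma^2B_t(f,f))+O(\sigma^3)$ in $L^2_z$.

Suppose that $u_0\mapsto u(t_0)$ is twice differentiable at $0$, say with $t_0>0$. Then
\begin{equation}\label{second}
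\|B_t(f,g)\|_{l^ql^2L^2}\lesssim\|f\|_{l^ql^2L^2}\|g\|_{l^ql^2L^2}
\end{equation}
for $t=t_0$ and all such $f,g$, real or complex. By scaling, \eqref{second} holds uniformly for $t=8^jt_0$.

Let $\hat g\ge0$ be a bump function supported in $|\zeta-(\frac32,0,0)|\le\frac14$, and let
\[
\hat f(\zeta)=\sum_{j=n+1}^{2n}4^j\hat g(2^j\zeta),\qquad\|f\|_{l^ql^2L^2}\sim n^{1/q}.
\]
Up to a constant,
\[
\hat B_t(\zeta)=\xi\int\frac{e^{it\Omega}-1}\Omega\hat f(\zeta_1)\hat g(\zeta-\zeta_1)\,d\zeta_1,\qquad\Omega=\omega(\zeta_1)+\omega(\zeta-\zeta_1)-\omega(\zeta),
\]
and $-\Omega\sim\xi_1$ by \eqref{res}. As $\Omega$ is real analytic and nonconstant in $\zeta_1$, the oscillating term tends to $0$ as $t\to\infty$ by the Riemann--Lebesgue lemma. For large $n$ the other term has modulus $\gtrsim n$ on a fixed ball. By Fatou's lemma, \eqref{second} implies $n\lesssim n^{1/q}$. This is false for $q>1$, which proves Theorem \ref{smooth}(2).

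\subsection{Ill-posedness}

We prove Theorem \ref{ill}. Take a real $\varphi$ with $\hat\varphi\in C_c^\infty(\{1<|\xi|<2\})$ and $\varphi(0)=1$, and put $\varphi_\mu=\varphi(\mu x,\mu^{1/2}y)$ for $\mu\le1$. Then $|\hat\varphi_\mu|\lesssim\mu^{-2}$. The spectrum of $\varphi_\mu$ meets $O(\mu^{-3})$ sets $\Gamma_{\mu,k}$, each of measure $\sim\mu^5$. So $d_\mu(\varphi_\mu)\lesssim\mu^{1-3/p}$. Let
\[
a_n=\frac1n\sum_{j=n+1}^{2n}\varphi_{2^{-j}},\qquad u_0^n=u_0+a_n.
\]
Under the assumptions of the theorem,
\[
\|a_n\|_{l^ql^pL^2}\lesssim n^{\frac1q-1}2^{-n(1-\frac3p)}\to0.
\]

Put $A_n=S(t)a_n$. The functions $A_n(t)$ are bounded in every $W^{k,\infty}$. Since $\|\partial_x\varphi_\mu\|_{L^2_z}\sim1$, the functions $\partial_xA_n(t)$ are bounded in every $H^k$, and they tend to $0$ uniformly. We have $\omega(\mu\xi,\mu^{1/2}\eta)=\mu^3\xi^3-|\eta|^2/\xi$. Hence $A_n$ converges locally uniformly to a real continuous function $\alpha(t)$ of time alone, with $\alpha(0)=1$.

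The difference $w_n=u^n-A_n$ solves
\[
\cL w_n+\partial_x(w_n^2+2A_nw_n+A_n^2)=0,\qquad w_n(0)=u_0.
\]
The energy method gives $|\frac d{dt}\|w_n\|_{H^4}|\lesssim1+\|w_n\|_{H^4}^2$, uniformly in $n$. So all $u^n$ exist on a common interval $[-T,T]$, on which $w_n$ is bounded in $H^4$ and $S(-t)w_n$ is uniformly Lipschitz in $H^3$. Along a subsequence $w_n(t)\rightharpoonup w(t)$ in $H^4$ for every $t$. The limit solves
\[
\cL w+\partial_x(w^2)+2\alpha(t)\partial_xw=0,\qquad w(0)=u_0.
\]
By uniqueness of solutions bounded in $H^4$,
\[
w(t,x,y)=u\Big(t,\,x-2\int_0^t\alpha(s)\,ds,\,y\Big).
\]
Decrease $T$ so that $\alpha>0$ on $[-T,T]$. A nonzero function in $L^2_z$ is not periodic in $x$, so $w(t)\ne u(t)$ for $0<|t|\le T$. For every block $C$ and large $n$ we have $P_Cu^n(t)=P_Cw_n(t)$, and this converges weakly to $P_Cw(t)$. Therefore $u^n(t)$ does not converge to $u(t)$ in $l^ql^pL^2$.

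\begin{thebibliography}{99}
\bibitem{B} J. Bourgain, \emph{On the Cauchy problem for the Kadomtsev--Petviashvili equation}, Geom. Funct. Anal. 3 (1993), 315--341.
\bibitem{C} X. Chen, \emph{Scattering for the KP-II equation}, arXiv:2610.13753.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004), 987--1014.
\bibitem{H} M. Hadac, \emph{On the local well-posedness of the Kadomtsev--Petviashvili II equation}, Ph.D. thesis, Universit\"at Dortmund, 2007.
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941; erratum 27 (2010), 971--972.
\bibitem{IPT} M. Ifrim, B. Pineau and D. Tataru, \emph{Global solutions for cubic quasilinear ultrahyperbolic Schr\"odinger flows}, arXiv:2504.06230.
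\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, arXiv:2205.12212.
\bibitem{ILM} P. Isaza, J. L\'opez and J. Mej\'ia, \emph{The Cauchy problem for the Kadomtsev--Petviashvili (KPII) equation in three space dimensions}, Comm. Partial Differential Equations 32 (2007), 611--641.
\bibitem{KL} H. Koch and J. Li, \emph{Global well-posedness and scattering for small data for the three-dimensional Kadomtsev--Petviashvili II equation}, Comm. Partial Differential Equations 42 (2017); arXiv:1608.06730.
\bibitem{KT} H. Koch and N. Tzvetkov, \emph{On finite energy solutions of the KP-I equation}, Math. Z. 258 (2008), 55--68.
\bibitem{MST} L. Molinet, J.-C. Saut and N. Tzvetkov, \emph{Well-posedness and ill-posedness results for the Kadomtsev--Petviashvili-I equation}, Duke Math. J. 115 (2002), 353--384.
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.
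\bibitem{R} J. L. Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer. J. Math. 106 (1984), 533--547.
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Int. Math. Res. Not. (2001), 299--328.
\bibitem{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998), 967--1000.
\bibitem{Tz} N. Tzvetkov, \emph{On the Cauchy problem for Kadomtsev--Petviashvili equation}, Comm. Partial Differential Equations 24 (1999), 1367--1397.
\end{thebibliography}

\end{document}
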